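\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Exact crossover exponents for self-avoiding polygons\\ on the honeycomb lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Self-avoiding polygons weighted by area are the standard model of a two-dimensional vesicle. Inflation makes them convex, and deflation is expected to turn them into branched polymers. We determine the exponents governing both crossovers on the honeycomb lattice. If $q<1$ is the area fugacity, the critical perimeter fugacity satisfies $x_c(q)-x_c(1)=(1-q)^{2/3+o(1)}$, which proves the predicted crossover exponent $\phi=2/3$. For a uniform polygon of perimeter $n$ we find the stretched-exponential order of both tails of the area and of the concavity index. The area tails match those of the conjectured Airy distribution. We also show that the transition to the dense phase is continuous, with $\alpha=1/2$. The proofs start from recent estimates of OpenAI on the diameter and local mass of honeycomb walks. We reach the area by swapping neighbouring bridge factors of the polygon.
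\end{abstract}

\section{Introduction}\label{s_intro}

Self-avoiding polygons (SAPs) have resisted exact enumeration, and most solved classes obey some convexity constraint. The distance of a polygon from convexity is measured by its \emph{concavity index} $m$, introduced by Enting et al.~\cite{EGRW}. On the square lattice the generating function was found by Lin~\cite{Lin} for $m=1$, and by James, Jensen and Guttmann~\cite{JJG} for $m=2$. The stated aim of the latter work was to understand the passage from convex polygons to general SAPs, as driven by a fugacity for the area or for the concavity index.

With an area fugacity $q$ one obtains the vesicle model of Leibler, Singh and Fisher~\cite{LSF}, in the lattice form of Fisher, Guttmann and Whittington~\cite{FGW}. For $q>1$ convex polygons dominate~\cite{PO}. For $q<1$ the polygons are thin, and are expected to behave as branched polymers. Ordinary SAPs lie at the tricritical point $q=1$ between these phases, and there are precise predictions for its neighbourhood. A polygon of perimeter $n$ should have diameter $n^{3/4}$~\cite{Nienhuis} and area $n^{3/2}$~\cite{Duplantier}. A small inflating pressure $\lambda$ should raise the area to $\lambda n^3$~\cite{MLFC}. Under deflation the critical perimeter fugacity should move by $(1-q)^{\phi}$, with crossover exponent $\phi=2/3$. Richard, Guttmann and Jensen~\cite{RGJ} conjectured that the whole scaling function is given by the Airy function, and Cardy~\cite{Cardy} supported this by a field-theoretic argument. Results of this kind have been proved for directed models such as staircase polygons~\cite{Prellberg}.

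For unrestricted SAPs the sharpest results concern the honeycomb lattice. Duminil-Copin and Smirnov~\cite{DCS} found its connective constant. A recent series of preprints by OpenAI establishes the exponent $3/4$ for walks~\cite{O4} and for polygons with a lower cutoff on the perimeter~\cite{O1}, as well as the response of a walk to a small force~\cite{O10}. These statements do not determine $\phi$. Bounds on diameter and local mass allow two arcs of a polygon to run side by side and enclose almost nothing. Moreover, $\phi$ depends on polygons that are exponentially rare.

In this paper we prove that $\phi=2/3$ on the honeycomb lattice. We also find the cost of every polynomial deviation of the area and of the size of a polygon, from the convex extreme to the dense one. We take five estimates from~\cite{O4,O1,O10} as given, and prove everything else. The main difficulty is to bound the number of polygons of small area.

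Section~\ref{s_defs} fixes notation and lists the quoted estimates, and section~\ref{s_results} states the results. In section~\ref{s_tech} we describe four operations on polygons. Section~\ref{s_hairpin} bounds the weight of a turning point, and section~\ref{s_derivation} assembles the proofs.

\section{Definitions and notation}\label{s_defs}

Throughout, $c$ and $C$ are positive constants that may change from line to line. A quantity is \emph{negligible in $n$} if it is $O(n^{-k})$ for every $k$.

\begin{description}
\item[The lattice:] The vertices of the honeycomb lattice are the centres of the triangles in the tiling by unit equilateral triangles. The horizontal lines of the tiling divide the plane into \emph{rows}, and a \emph{port} is a point where a lattice edge crosses one of them. Any two ports differ by a lattice translation. We use coordinates $(X,Y)$, where $X$ is the abscissa and $Y$ counts rows, so that a hexagonal \emph{cell} has area 1. Distances are Euclidean. Each vertex has $X\in\frac12\mathbb Z$. It has one vertical edge, and two slanted edges leading to the vertices at $X\pm\frac12$ in the same row. The lines $Y\in\mathbb Z$ and $X\in\frac12\mathbb Z$ are mirror lines.

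\item[Weights:] Walks are self-avoiding and are counted from a fixed vertex. The length $|\omega|$ of a path is its number of edges, a half-edge counting $\frac12$. Its \emph{weight} is $x_c^{|\omega|}$, where $x_c=(2+\sqrt2)^{-1/2}$ is the critical fugacity~\cite{DCS}. The weight of a set is the sum of the weights of its members.

\item[Polygons:] A polygon $P$ is a simple cycle, counted up to translation. It has even perimeter $|P|$, area $A$ and diameter $D$. We write $p_n$ for the number of polygons of perimeter $n$, and $\Pr_n$ for the uniform distribution on them.

\item[Concavity index:] The \emph{span} $W$ of a polygon is the number of lines of the tiling, in all three directions, that it crosses. Each edge crosses one line, and each of the $W$ lines is crossed at least twice. The concavity index is $m=|P|/2-W\ge0$. On the square lattice the same rule gives the index of~\cite{EGRW}. We have
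\begin{equation}\label{e_compare}
 cD\le W\le CD \qquad\mbox{and}\qquad A\le CW^2 .
\end{equation}

\item[Generating function:] Let $G(x,q)=\sum_P x^{|P|}q^{A(P)}$. For $0<q\le1$ its radius of convergence in $x$ is denoted by $x_c(q)$, so that $x_c(1)=x_c$.

\item[Bridges:] A \emph{bridge} is a self-avoiding path from a port to a higher port that otherwise lies strictly between the horizontal lines through its ends. It has displacement $(X,H)$ and diameter $D$, and is counted up to translation. Cutting at every horizontal line of the tiling that is crossed just once splits it into irreducible bridges, which we call its \emph{factors}. Conversely, any list of irreducible bridges concatenates to a bridge, and weights multiply. The irreducible bridges are permuted by reflection in a vertical line, and also by reversal followed by reflection in a horizontal line.
\end{description}

\noindent The quoted estimates are as follows.

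\begin{enumerate}
\item[(A)] The walks of diameter at most $R$ have weight at most $R^C$, for $R\ge2$ \cite[section~3]{O4}.

\item[(B)] Fix $\delta>0$. Except with probability negligible in $n$, a uniform $n$-step walk has diameter at most $n^{3/4+\delta}$, and has at most $n^\delta s^{4/3}$ vertices in every disc of radius $s\in[1,n]$ centred at one of its vertices \cite[Theorem~1.1]{O4}.

\item[(C)] $\sum_{t\ge n}p_tx_c^t=n^{-3/2+o(1)}$ \cite[section~1]{O1}.

\item[(D)] The weights of the irreducible bridges sum to one, as in Kesten's identity~\cite{Kesten}. Under this probability law, $\Pr(D>r)\le Cr^{-3/4}$ and $1-\E e^{-H/r}\ge cr^{-3/4}$ for $r\ge1$ \cite[section~2]{O10}.

\item[(E)] Fix $\eta>0$ and a continuous piecewise linear function $f$ on $[0,1]$ with $f(0)=0$. A bridge of height $H$ \emph{follows} $f$ if $|X-Hf(Y/H)|\le\eta H$ at each of its points, with coordinates measured from its start. For large $H$, the bridges of height $H$ that follow $f$ have weight at least $cH^{-1/4}$ (the guide corridor theorem of~\cite{O1}).
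\end{enumerate}

By (D), the weight of a set of bridges with exactly $j$ factors is a probability for $j$ independent factors. We use (E) only with $\eta=10^{-3}$ and $f\in\{0,f_0,-f_0\}$, where $f_0$ interpolates linearly between $f_0(0)=0$, $f_0(\frac12)=\frac1{10}$ and $f_0(1)=-\frac1{10}$.

\section{Exact exponents}\label{s_results}

Our first result gives the shape of the phase boundary at the tricritical point.

\begin{thm}\label{t_phi}
As $q\uparrow1$, \ $x_c(q)-x_c=(1-q)^{2/3+o(1)}$.
\end{thm}

The second describes polygons of fixed perimeter. Recall that $W=n/2-m$.

\begin{thm}\label{t_tails}
For fixed $a$ and $b$, as $n\to\infty$ through the even integers,
\begin{align}
 \Pr\nolimits_n(A\le n^a)&=\exp(-n^{3-2a+o(1)}), & 1&<a<3/2,\label{e_smallA}\\
 \Pr\nolimits_n(A\ge n^a)&=\exp(-n^{2a-3+o(1)}), & 3/2&<a<2,\label{e_largeA}\\
 \Pr\nolimits_n(W\le n^b)&=\exp(-n^{3-4b+o(1)}), & 1/2&<b<3/4,\label{e_smallW}\\
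 \Pr\nolimits_n(W\ge n^b)&=\exp(-n^{4b-3+o(1)}), & 3/4&<b<1.\label{e_largeW}
\end{align}
\end{thm}

In particular the $k$th moment of the area is $n^{3k/2+o(1)}$ for every real $k$. The conjecture of~\cite{RGJ} says that a multiple of $A/n^{3/2}$ converges to the Airy distribution, whose tails have logarithms of order $-z^{-2}$ at zero and $-z^2$ at infinity~\cite{Janson}. Setting $z=n^{a-3/2}$ gives the exponents in \eqref{e_smallA} and \eqref{e_largeA}.

We can now follow the polygon as either of the fugacities proposed in~\cite{JJG} is turned on.

\begin{cor}\label{c_fugacity}
Fix $\lambda>0$, and weight the polygons of perimeter $n$ as in the first column below. Then the last column holds in probability.
\[
\begin{array}{lll}
 \exp(-\lambda n^{-s}A),\qquad & 0<s<3/2,\qquad & A=n^{1+s/3+o(1)};\\
 \exp(+\lambda n^{-s}A), & 1<s<3/2, & A=n^{3-s+o(1)};\\
 \exp(-\lambda n^{-s}m), & 0<s<3/4, & W=n^{1-s/3+o(1)};\\
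 \exp(+\lambda n^{-s}m), & -1/2<s<3/4,\qquad & W=n^{(3+s)/5+o(1)}.
\end{array}
\]
\end{cor}

Thus any fixed concavity fugacity greater than one changes the size exponent from $3/4$ to $3/5$.

Finally, for $x>x_c$ a confined path fills its container~\cite{Madras,DKY}. Let $Z_L(x)=\sum_{D(P)\le L}x^{|P|}$, and let $\langle|P|\rangle_{L,x}$ be the mean perimeter in this ensemble.

\begin{thm}\label{t_dense}
Let first $L\to\infty$ and then $x\downarrow x_c$. The upper and lower limits of $L^{-2}\log Z_L(x)$ are both $(x-x_c)^{3/2+o(1)}$. Those of the density $L^{-2}\langle|P|\rangle_{L,x}$ are both $(x-x_c)^{1/2+o(1)}$.
\end{thm}

The transition to the dense phase is therefore continuous, with the value $2-\alpha=3/2$ predicted by Nienhuis~\cite{Nienhuis}. The hard half of each theorem comes from the following bound.

\begin{prop}\label{p_main}
Let $0<\epsilon<1/2$. For all large integers $h$ and all $n\ge h^{4/3+\epsilon}$,
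\begin{equation}\label{e_main}
 \sum_{|P|=n}x_c^n\exp\big(-h^{-2+\epsilon}A(P)\big)\le\exp\big(-nh^{-4/3-\epsilon}\big).
\end{equation}
\end{prop}

\section{Enumeration techniques}\label{s_tech}

\subsection{Walk and bridge basics}

Call a walk or polygon of length $n$ \emph{$\delta$-regular} if its diameter is at most $n^{3/4+\delta}$ and its width in every direction is at least $n^{3/4-\delta}$.

\begin{lem}\label{l_regular}
For each $\delta>0$, the walks and polygons of length $n$ that are not $\delta$-regular have weight negligible in $n$.
\end{lem}

\begin{proof}
Apply (B) with $\delta'=\delta/8$. By (A), the exceptions have negligible weight. Suppose any other walk lies in a strip of width $w\in[1,n^{3/4}]$. It is covered by $Cn^{3/4+\delta'}/w$ discs of radius $2w$ centred at its vertices. Hence $n\le Cn^{3/4+2\delta'}w^{1/3}$, so $w\ge cn^{3/4-6\delta'}$. For polygons, delete an edge.
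\end{proof}

Let $H_i$ and $D_i$ be the heights and diameters of independent factors. By (D) we have $\E[e^{D/r};D\le r]\le1+Cr^{-3/4}$, and the exponential Markov inequality gives
\begin{gather}
 \Pr(H_1+\dots+H_j\le r)\le\exp(1-cjr^{-3/4}),\label{e_slow}\\
 \Pr\Big(\max_{i\le j}D_i\le r,\ D_1+\dots+D_j\ge yr\Big)\le\exp(Cjr^{-3/4}-y).\label{e_fast}
\end{gather}

\begin{lem}\label{l_guides}
There is a constant $C_0$ such that the following hold for large $s$ and $g\ge C_0s^{3/4}$.
\begin{enumerate}
\item[(i)] For each $f\in\{0,\pm f_0\}$, the bridges that follow $f$, have height in $[s,1.001s]$ and have at most $g$ factors have weight at least $cs^{3/4}$.
\item[(ii)] If $\gamma$ and $\gamma'$ are independent bridges with $g$ factors each, then with probability at least $c$,
\[
 d(\gamma,\gamma'):=|X(\gamma)H(\gamma')-X(\gamma')H(\gamma)|\ge s^2/11 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
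Without the limit on the number of factors, (i) follows by summing (E) over heights. By \eqref{e_slow}, the limit removes weight at most $Cs^{3/4}e^{-cC_0}$, which is less than half if $C_0$ is large.

A bridge in (i) that follows $-f_0$ has $X\ge s/11$. So for some $j\le\lceil C_0s^{3/4}\rceil$, a bridge with $j$ factors has $X\ge s/11$ with probability at least $c$. The displacement of the other $g-j$ factors is symmetric, so $\Pr(X(\gamma)\ge s/11)\ge c/2$. By \eqref{e_slow} and symmetry, $H(\gamma')\ge s$ and $X(\gamma')\le0$ with probability at least $1/4$. This gives (ii).
\end{proof}

\subsection{Joining polygons}

We use the usual concatenation. Given $P$ and $P'$, select a rightmost cell of $P$ and a leftmost cell of $P'$ by a fixed rule. Place the second two units to the right of the first, and add the cell between them. The new cell touches only these two, so the result is a polygon with perimeter $|P|+|P'|+2$ and area $A(P)+A(P')+1$. The vertical line through its centre is the only one with length $|P|+1$ of the polygon on its left. The join can therefore be undone when $|P|$ is known.

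Call $t$ \emph{$\delta$-good} if the $\delta$-regular polygons of perimeter $t$ have weight at least $t^{-3}$. By (C), the polygons with perimeter in $[M,M^{1+\delta}]$ have weight $M^{-3/2+o(1)}$. By lemma~\ref{l_regular}, this interval contains a $\delta$-good number for every large $M$.

\begin{lem}\label{l_every}
For $\delta>0$ and all large even $n$, the polygons with perimeter $n$ and diameter at most $n^{3/4+\delta}$ have weight at least $\exp(-n^\delta)$.
\end{lem}

\begin{proof}
We may assume $\delta<1$. Put $\delta'=\delta/4$ and start with $u=n-10$. While $u>n^{\delta'}$, choose a $\delta'$-good $t\in[u^{1-\delta'},u^{1-\delta'^2}]$, take $\lfloor u/(t+2)\rfloor$ regular polygons of perimeter $t$, and replace $u$ by its remainder modulo $t+2$. This stops after a bounded number of rounds, having used at most $Cn^{\delta'}$ polygons. Join them all to one polygon of perimeter $u+10$, which exists because every even perimeter from 10 onwards occurs. The results have perimeter $n$, diameter at most $Cn^{3/4+2\delta'}$ and total weight at least $\exp(-Cn^{\delta'}\log n)$.
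\end{proof}

Together with (C), this gives
\begin{equation}\label{e_norm}
 \exp(-n^{o(1)})\le p_nx_c^n\le C .
\end{equation}

\subsection{Tiling by reflection}

The next construction prescribes the coarse shape of a polygon. Related block constructions appear in~\cite{Madras,DKY}.

\begin{lem}\label{l_tiles}
Let $t$ be large and $\delta$-good. There is a tiling of the plane by congruent rectangles, indexed by $\mathbb Z^2$ and with sides between $t^{3/4-\delta}$ and $2t^{3/4+\delta}$, with the following property. To each square lattice polygon $\Pi$ with $N$ vertices there corresponds a set of honeycomb polygons of weight at least $t^{-CN}$. They lie in the tiles of $\Pi$ and enclose all tiles inside $\Pi$. Each tile of $\Pi$ contributes a length in $[t/2,t+1]$ that depends only on the tile and on the two sides through which $\Pi$ passes.
\end{lem}

\begin{proof}
Enclose a regular polygon of perimeter $t$ in the smallest open rectangle bounded by mirror lines. Connect a highest and a lowest vertex to the horizontal sides by their unused vertical half-edges. Connect a leftmost and a rightmost vertex to the vertical sides by their unused slanted edges. The four vertices are distinct, since a highest or lowest vertex uses both of its slanted edges. Call the four points reached on the sides \emph{gates}. None is a corner. Any two gates are joined by a path that follows the longer arc of the polygon between the corresponding vertices, and this path has length in $[t/2,t+1]$.

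By the pigeonhole principle, we may fix the rectangle, the gates and the six lengths and keep a set of polygons of weight at least $t^{-C}$. A polygon is determined by one of its paths and the complementary arc. The possible arcs have weight at most $t^C$ by (A), so for each pair of gates the paths have weight at least $t^{-C}$.

Tile the plane by reflecting the rectangle in its sides. The gates of adjacent tiles coincide. In each tile of $\Pi$, choose independently a reflected path between the appropriate gates. The paths lie in disjoint open tiles apart from their ends, so they form a polygon, and it winds around the other tiles as $\Pi$ does. All these polygons pass through a common gate, so identifying translates costs a factor of at most $CNt$.
\end{proof}

\subsection{Unfolding polygons}\label{s_unfold}

We cut a polygon into bridges at alternating extrema, in the manner of Hammersley and Welsh~\cite{HW}. The extrema are chosen by the rule of Neveu and Pitman~\cite{NP}.

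Fix an integer $h$. Orient $P$ anticlockwise, and let $v_0$ be the leftmost of its lowest vertices. If its top and bottom rows differ by less than $h$, put $K=0$. Otherwise follow $P$ from $v_0$ until it first lies $h$ rows below the highest row so far, and let $v_1$ be the first highest vertex of the part traversed. Then follow $P$ from $v_1$ until it first lies $h$ rows above the lowest row since $v_1$, and let $v_2$ be the first lowest vertex of that part. Continue alternately. A search for a maximum always ends, because $P$ must return to its lowest row. When a search for a minimum runs into $v_0$, put $v_K=v_0$ and stop.

The arc from $v_{i-1}$ to $v_i$ stays between the rows of its ends, which differ by at least $h$. It is also \emph{$h$-monotone}, meaning that it either never falls by $h$ rows or never rises by $h$ rows. Add the unused vertical half-edge at each end, and reflect the arc if it descends. This gives a bridge, which we call the $i$th \emph{piece}. The list of pieces determines $P$, and their total length is $|P|+K$.

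Two bridges from the same port share their first vertex $v$. We say that they form a \emph{hairpin} if they share no other vertex, and at least one of them has no other vertex as low as $v$. If $K>2$, the two pieces at each of $v_1,\dots,v_{K-1}$, read away from that vertex and reflected if necessary, form a hairpin. A hairpin remains one if each arm is cut back to a positive number of initial factors.

\subsection{Swapping bridges}\label{s_swap}

A \emph{site} on a polygon is a subpath made of two consecutive bridges $\gamma$ and $\gamma'$, or the reflection of such a path in a horizontal line. A \emph{swap} replaces $\gamma\gamma'$ by $\gamma'\gamma$. The new subpath is self-avoiding, and has the same ends and occupies the same rows as the old one. It may collide with the rest of the polygon. Whatever the shapes of the two bridges, the signed area $\oint X\,\mathrm{d}Y$ changes by exactly $\pm d(\gamma,\gamma')$, since each bridge is translated by plus or minus the displacement of the other.

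A thin polygon is penalised at its sites in one of two ways. If a swap is blocked, the polygon has lost entropy. If it is allowed, one of the two states has a large area. The following lemma combines the two effects.

\begin{lem}\label{l_swap}
Let $P$ have $N$ disjoint sites, none meeting its lowest row, and suppose that $\lambda d\ge5$ at every site. Of the $2^N$ closed curves obtained by swaps, let $\mathcal V$ be the set of those that are self-avoiding. Then
\[
 2^{-N}\sum_{P'\in\mathcal V}e^{-\lambda A(P')}\le3\,(0.96)^N .
\]
\end{lem}

\begin{proof}
All members of $\mathcal V$ pass through the lowest vertex $v_0$ in the same direction, so their signed areas equal their areas. Label the two states of each site $+$ and $-$, with $+$ giving the larger signed area. Call a member of $\mathcal V$ \emph{minimal} if no single change from $+$ to $-$ keeps it in $\mathcal V$. Every member can be made minimal by successive changes of this kind, each of which lowers $\lambda A$ by at least 5. It is determined by the minimal member reached and the set of sites changed. Since areas are positive,
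\[
 \sum_{P'\in\mathcal V}e^{-\lambda A(P')}\le(1+e^{-5})^N\,\#\{\mbox{minimal members}\}.
\]

At most $(3/2^{2/3})^N\le1.89^N$ configurations have fewer than $N/3$ sites in state $+$. We count the other minimal members by the coding argument of Paturi, Pudl\'ak and Zane~\cite{PPZ}. Number the sites. If a site of a minimal member is in state $+$, then its state $-$ collides with the fixed part of the polygon, with an earlier site or with a later site. Call the site \emph{forward-forced} in the first two cases and \emph{backward-forced} in the third. One of these two types occurs at least $N/6$ times.

When the sites are read in order, the states already read show whether the state $-$ of the next site collides with the fixed part or with an earlier site. A member with at least $N/6$ forward-forced sites is therefore specified by a string of $\lfloor5N/6\rfloor$ bits. The same holds for backward-forced sites, read in reverse order. So there are at most $1.89^N+2\cdot2^{5N/6}\le3\,(1.89)^N$ minimal members. Finally, $1.89\,(1+e^{-5})/2<0.96$.
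\end{proof}

\section{The weight of a hairpin}\label{s_hairpin}

To find many sites we must show that many pieces have many factors. This needs a sharp bound on the weight of a turning point. Avoidance estimates for adjacent renewal paths play a similar role in~\cite{O4}. We give a direct proof of the form we need. The idea is that if hairpins were too plentiful, we could nest them into more spirals than (A) allows.

Let $\alpha$ and $\beta$ be independent infinite concatenations of independent factors, started at the same port. Write $\alpha[j]$ for the first $j$ factors of $\alpha$, and $\alpha_j$ for the port at which they end. Let $\tau$ be the least $j\ge1$ for which $\alpha[j]$ and $\beta$ do not form a hairpin, and put
\[
 u_j=\Pr(\tau>j),\qquad U(J)=\sum_{0\le j<J}u_j .
\]
As $u_j$ is non-increasing, so is $U(J)/J$, and $Ju_J\le U(J)\le J$. Let $u_{j,j'}$ be the probability that $\alpha[j]$ and $\beta[j']$ form a hairpin, with $u_{j,j'}=1$ if $jj'=0$. The arm that ends lower cannot meet any continuation of the other, so
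\begin{equation}\label{e_arms}
 u_{j,j'}\le u_j+u_{j'} .
\end{equation}

\begin{prop}\label{p_hairpin}
$U(J)=J^{o(1)}$ as $J\to\infty$.
\end{prop}

\subsection{Nesting hooks}

An \emph{$(r,R)$-hook} is a hairpin of diameter at most $R$, with a short arm and a long arm, that satisfies two conditions. The end of the short arm is at distance more than $r$ from the long arm. The long arm stops with the first of its factors that ends at least $2r$ rows above the end of the short arm. Let $S(r,R)$ be the sum, over all such hooks, of the product of the weights of the two arms.

\begin{lem}\label{l_spiral}
If $2\le r_i\le R_i$ and $r_{i+1}\ge2R_i$, then $\prod_{i=1}^kS(r_i,R_i)\le2^kR_k^{C}$, with $C$ independent of $k$.
\end{lem}

\begin{proof}
Choose one hook of each size, and turn the even-numbered ones upside down. Traverse each from the end of its short arm to the end of its long arm, omitting the doubled half-edge at the tip. Concatenate these paths in order.

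Suppose the first $i$ hooks form a self-avoiding path $\Gamma_i$ lying on one side of the horizontal line through its end. It has diameter at most $2R_i\le r_{i+1}$. The next short arm lies on the other side of that line. The next long arm stays more than $r_{i+1}$ away from the end of $\Gamma_i$, so it misses $\Gamma_i$, and it ends beyond all of $\Gamma_i$. Thus $\Gamma_{i+1}$ has the same two properties.

We now recover the hooks from $\Gamma_k$. The last tip is the first or the last vertex at the appropriate extreme height of $\Gamma_k$. The previous tip is found in the same way from the part of $\Gamma_k$ before the last tip, and so on. This leaves at most $2^k$ choices. Given the tips, the first short arm is known, and the stopping rule for long arms determines the other arms in turn. The weight of $\Gamma_k$ is at least the product of the weights of its arms, so (A) completes the proof.
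\end{proof}

\subsection{Making hooks from hairpins}

\begin{lem}\label{l_hooks}
Fix $k_0$. If $\Lambda$ is large, $\Lambda^{10}\le J\le\Lambda^{k_0}$ and $U(2J)-U(J)\ge U(2J)/\Lambda$, then
\[
 S(r,R)\ge c\,U(2J)/\Lambda^2,\qquad\mbox{where } r=\Lambda^{-7}J^{4/3},\quad R=\Lambda^{12}J^{4/3}.
\]
\end{lem}

\begin{proof}
Put $g=\lfloor J/\Lambda^4\rfloor$ and $s=(g/\Lambda)^{4/3}$, so that $r=o(s)$.

\emph{Safe times.} For $j\ge J$, let $F_j$ be the weight of the bridges from $\alpha_j$ that have at most $g$ factors and meet $\beta$. Then
\[
 \sum_{j\ge J}\E[F_j;\tau>j]=\sum_{i=1}^g\sum_{j\ge J}(u_j-u_{j+i})\le g^2u_J .
\]
Call $j\in[J,2J)$ \emph{safe} if $\tau>j$ and $F_j\le s^{3/4}/\Lambda=g/\Lambda^2$. The expected number of $j\in[J,2J)$ with $\tau>j$ is $U(2J)-U(J)$. By Markov's inequality, the expected number of these that are not safe is at most $g\Lambda^2u_J\le U(J)/\Lambda^2$. So the expected number of safe $j$ is at least $U(2J)/(2\Lambda)$.

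\emph{Separating the arms.} Let $j$ be safe, and take $\alpha_j$ as the origin. By lemma~\ref{l_guides}(i), there are bridges following $f_0$ and $-f_0$, with heights in $[s,1.001s]$, that avoid $\beta$. At the heights of the box
\[
 \mathcal B=\{|X|<0.05s,\ \ 0.4s<Y<0.55s\},
\]
the first lies to the right of $\mathcal B$ and the second to the left. At height $s$ their order is reversed, so they meet above $\mathcal B$. Their union thus contains a closed curve that winds around every point of $\mathcal B$. Since $\beta$ is connected and unbounded, it misses $\mathcal B$.

Now apply lemma~\ref{l_guides}(i) with $f=0$ and with $s/2$ in place of $s$. These bridges end in $\mathcal B$, at distance at least $0.03s>r$ from its boundary. As $j$ is safe, those that avoid $\beta$ have weight at least $cs^{3/4}=cg/\Lambda$. Sum over safe $j$. Each final time $j'$ arises from at most $g$ values of $j$, so
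\begin{equation}\label{e_separated}
 \sum_{J<j'<3J}\Pr\big(\tau>j',\ \dist(\alpha_{j'},\beta)>r\big)\ge c\,U(2J)/\Lambda^2 .
\end{equation}

\emph{Bounding the diameter.} Put $\rho_1=(\Lambda^3J)^{4/3}$, $\rho_2=(\Lambda^8J)^{4/3}$ and $J'=\lceil\Lambda^5J\rceil$. Each factor is independent of the earlier factors and of the other arm. The part of \eqref{e_separated} in which $\alpha[j']$ has a factor of diameter greater than $\rho_1$ is therefore at most
\[
 3J\sum_{i<3J}u_i\,C\rho_1^{-3/4}\le C\,U(J)/\Lambda^3 .
\]
By \eqref{e_arms}, the part in which $\beta[J']$ has a factor of diameter greater than $\rho_2$ is at most
\[
 \sum_{j'<3J}\ \sum_{i<J'}(u_{j'}+u_i)\,C\rho_2^{-3/4}\le6J'U(J)\,C\rho_2^{-3/4}\le C\,U(J)/\Lambda^3 .
\]
Discard both parts. By \eqref{e_slow} and \eqref{e_fast}, at a further loss of $CJe^{-c\Lambda}=o(\Lambda^{-3})$ we may assume that $\alpha[j']$ has diameter at most $\Lambda\rho_1$, and that $\beta[J']$ has height at least $3\Lambda\rho_1$ and diameter at most $\Lambda\rho_2$. Then $\beta[J']$ ends more than $2r$ rows above $\alpha_{j'}$. Stopping $\beta$ by the rule for long arms gives a hook of diameter at most $\Lambda(\rho_1+\rho_2)\le R$. Each hook arises with probability equal to the product of the weights of its arms, and the lemma follows.
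\end{proof}

\begin{proof}[Proof of proposition~\ref{p_hairpin}]
Suppose instead that, for some $\kappa\in(0,1]$, there are arbitrarily large powers of two $J_0$ with $U(J_0)\ge J_0^\kappa$. Fix a large integer $k$. Put $\Lambda=J_0^{\kappa/(30k)}$ and $y_i=J_0^{\kappa/2}\Lambda^{15(i-1)}$ for $1\le i\le k$, so that $4y_k\le U(J_0)$.

Consider the powers of two $J$ with $y_i\le U(J)<4y_i$. There are at most $\log_2J_0$ of them. Since $U(2J)\le2U(J)$, their increments $U(2J)-U(J)$ sum to at least $2y_i$. So one of them, $J_i$, has an increment of at least $2y_i/\log_2J_0\ge U(2J_i)/\Lambda$. Also $J_i\ge U(J_i)\ge\Lambda^{10}$. Lemma~\ref{l_hooks} now gives $S(r_i,R_i)\ge J_0^{\kappa/3}$ for the corresponding $r_i$ and $R_i$.

As $U(J)/J$ is non-increasing, $J_{i+1}/J_i\ge\Lambda^{15}/4$, and hence $r_{i+1}\ge2R_i$. Moreover $R_k\le J_0^2$. Lemma~\ref{l_spiral} yields $J_0^{k\kappa/3}\le2^kJ_0^{2C}$. This is false for $k>6C/\kappa$ and large $J_0$.
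\end{proof}

\section{Derivation of the exponents}\label{s_derivation}

We first prove proposition~\ref{p_main}. Put $\lambda=h^{-2+\epsilon}$, $\kappa=\epsilon/6$, $\theta=\kappa/100$ and
\[
 \ell=\lfloor h^{4/3+\epsilon/2}\rfloor,\qquad M=\lfloor(n-1)/\ell\rfloor,\qquad J=\lfloor h^{3/4-\kappa}\rfloor .
\]
Note that $M\ge h^{\epsilon/2}/2$. Unfold each polygon of perimeter $n$ into its $K$ pieces, as in section~\ref{s_unfold}. Call a piece \emph{rich} if it has at least $J$ factors. We divide the polygons into three cases. In the first two we discard the factor $e^{-\lambda A}\le1$.

\subsection{Case 1: few pieces}

Suppose that $K\le M/4$. We claim that the $h$-monotone walks of length $\ell$ have weight negligible in $h$. Take $\delta$ small compared with $\epsilon$, and cut such a walk into subwalks of length $\ell'=\lfloor h^{4/3+\epsilon/4}\rfloor$ and a remainder. A $\delta$-regular subwalk has vertical width at least $\ell'^{\,3/4-\delta}$, which is much greater than $h$. By monotonicity it advances by at least half this amount, always in the same direction. If all the subwalks are regular, the walk therefore has diameter at least $c(\ell/\ell')\ell'^{\,3/4-\delta}>\ell^{3/4+\delta}$. So the walk or one of its subwalks is irregular, and the claim follows from lemma~\ref{l_regular} and (A).

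Starting at $v_0$, cut the polygon into $M$ walks of length $\ell$ and a remainder. At least $M/2$ of these walks contain none of $v_1,\dots,v_K$, and so are $h$-monotone. For any fixed $k$, the weight of this case is thus at most
\[
 2^Mh^{C(M+1)}h^{-kM/2}.
\]
Taking $k$ large, this is at most $e^{-M}$.

In the other two cases we fix $K>M/4$. Then $K$ is large and $n\le Kh^2$, and the pieces have at most $2n$ factors in all.

\subsection{Case 2: many pieces, of which few are rich}

Suppose that at most $\theta K$ pieces are rich. Call a factor a \emph{jump} if its diameter exceeds $h^{1-\kappa}$. A piece that is not rich is \emph{ordinary} if it contains a jump, and \emph{exceptional} otherwise. There are at most $3^K$ ways to assign types to the pieces, and we fix one.

Every piece has diameter at least $h/2$. By \eqref{e_fast}, the exceptional pieces have weight at most $J\exp(C-h^\kappa/2)$. The numbers of factors of all the rich pieces can be chosen in at most
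\[
 \max_{i\le\theta K}\binom{2n}{i}\le(2eh^2/\theta)^{\theta K}
\]
ways, and each choice carries weight at most one.

Split each ordinary piece into a head, its first jump and a tail. The head and tail have fewer than $J$ factors each, and may be empty. The jump contributes weight at most $Ch^{-3(1-\kappa)/4}$. If pieces $i$ and $i+1$ are both ordinary, the tail of the first and the head of the second form a hairpin unless one of them is empty. By \eqref{e_arms}, this pair contributes at most
\[
 \sum_{j,j'<J}u_{j,j'}\le2J\,U(J).
\]
Any other head or tail contributes at most $J$. It is adjacent to $v_0$ or to a piece that is not ordinary. We drop all remaining constraints, so that these contributions multiply.

Charge each pair to the earlier of its two pieces. By proposition~\ref{p_hairpin}, an ordinary piece then accounts for at most
\[
 Ch^{-3(1-\kappa)/4}\,2J\,U(J)\le h^{-\kappa/4+o(1)}\le h^{-\kappa/5}.
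\]
An exceptional piece, together with the tail and head adjacent to it, obeys the same bound. The weight of this case is therefore at most
\[
 (3/x_c)^K\,J^2\,h^{-\kappa(1-\theta)K/5}\,(2eh^2J^2/\theta)^{\theta K}\le h^{-\kappa K/8}\le e^{-K}.
\]

\subsection{Case 3: many rich pieces}

Suppose that more than $\theta K$ pieces are rich. Fix the number of factors in every piece, which can be done in at most $\binom{2n}{K}\le(2eh^2)^K$ ways. Sample all the factors independently. The contribution to \eqref{e_main} is then $x_c^{-K}\E[\Phi]$, where $\Phi=e^{-\lambda A(P)}$ if the sample is the list of pieces of a polygon $P$ of perimeter $n$, and $\Phi=0$ otherwise.

Put $g=\lfloor h^{3/4-2\kappa}\rfloor$. In each rich piece, use factors $2,\dots,J-1$ to form at least $h^\kappa/3$ disjoint sites, each made of two bridges with $g$ factors. Call a site \emph{active} if $\lambda d\ge5$, and let $N$ be the number of active sites. Since $\lambda g^{8/3}\ge ch^{\epsilon/9}$, lemma~\ref{l_guides}(ii) with $s=(g/C_0)^{4/3}$ shows that the sites are active independently, each with probability at least $c$.

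A swap preserves the weight of the sample and the set of active sites. We may therefore replace $\Phi$ by its average over all swaps of active sites. Either this average is zero, or one of the samples averaged comes from a polygon. In the latter event no site meets the lowest row of the polygon, since we excluded the first and last factor of each piece. Lemma~\ref{l_swap} then bounds the average by $3(0.96)^N$. Hence
\[
 \E[\Phi]\le3\,\E[0.96^N]\le3\exp(-c\,\theta Kh^\kappa),
\]
and this case contributes at most $3(2eh^2/x_c)^K\exp(-c\,\theta Kh^\kappa)\le e^{-K}$.

\medskip
Adding the three cases and summing over $K$, the left side of \eqref{e_main} is at most $Ce^{-M/4}$. Since $M\ge\frac12h^{\epsilon/2}\cdot nh^{-4/3-\epsilon}$, proposition~\ref{p_main} follows. \qed

\subsection{The tails of the area and the concavity index}

\begin{proof}[Proof of theorem~\ref{t_tails}]
By \eqref{e_norm} we may estimate weights in place of probabilities. By \eqref{e_compare} it is enough to prove the upper bounds in \eqref{e_smallA} and \eqref{e_largeW}, and the lower bounds in \eqref{e_smallW} and \eqref{e_largeA}. Below, $\zeta>0$ is arbitrarily small, and $\epsilon$ and $\delta$ are small compared with $\zeta$.

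\emph{Small area, upper bound.} Take $h=\lceil n^{3(a-1)/2+\zeta}\rceil$. Then $h^{-2+\epsilon}n^a\le\frac12nh^{-4/3-\epsilon}$. By proposition~\ref{p_main}, the polygons with $A\le n^a$ have weight at most
\[
 \exp(-\tfrac12nh^{-4/3-\epsilon})\le\exp(-n^{3-2a-2\zeta}).
\]

\emph{Large span, upper bound.} Put $N=\lfloor n^{4b-3-\zeta}\rfloor$. A polygon with $W\ge n^b$ has two vertices at distance at least $cn^b$. Starting from one of them, cut it into $N$ walks of diameter at least $cn^b/(2N)$ and a remainder. At least $N/2$ of these walks have length at most $2n/N$. Their diameters are at least $cn^{3-3b+\zeta}$, whereas $(2n/N)^{3/4}\le Cn^{3-3b+3\zeta/4}$. They are therefore not $\delta$-regular, and their lengths are at least a fixed power of $n$. Such walks have weight negligible in $n$. With (A), the total weight is at most $2^Nn^{C(N+1)}n^{-kN/2}$ for any fixed $k$, and so at most $e^{-N}$.

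\emph{Small span, lower bound.} Choose a $\delta$-good $t$ between $n^{4b-2-\zeta}$ and $n^{4b-2-\zeta/2}$, and put $k=\lceil\sqrt{n/t}\,\rceil$. On the square lattice, take the comb formed by a row of $2k-1$ squares with a column of $k$ further squares above every other one. Build it one square at a time, keeping it connected, and apply lemma~\ref{l_tiles} to its boundary at each stage. The resulting perimeter starts below $5t$, changes by less than $5t$ at each stage, and ends at $k^2t\ge n$ or more. At some stage it therefore equals some $n'\in[n-6t,n-t]$, and at most $2n/t$ tiles are then in use. Join these polygons to those of perimeter $n-n'-2$ given by lemma~\ref{l_every}. The results have perimeter $n$ and span at most $Ckt^{3/4+\delta}\le n^b$. Their weight is at least
\[
 \exp\big(-C(n/t)\log n-n^\delta\big)\ge\exp(-n^{3-4b+2\zeta}).
\]

\emph{Large area, lower bound.} Choose a $\delta$-good $t$ between $n^{4-2a-\zeta}$ and $n^{4-2a-\zeta/2}$. Apply lemma~\ref{l_tiles} to a square of side $\lfloor n/(10t)\rfloor$. This gives polygons of perimeter at most $n/2$ and area at least $c(n/t)^2t^{3/2-2\delta}\ge n^a$. Make up the perimeter to $n$ by joining, using lemma~\ref{l_every}. The weight is at least $\exp(-n^{2a-3+2\zeta})$.
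\end{proof}

\begin{proof}[Proof of corollary~\ref{c_fugacity}]
For the first line put $a_*=1+s/3$, so that $a_*-s=3-2a_*$. By \eqref{e_smallA}, the mean of $\exp(-\lambda n^{-s}A)$ under $\Pr_n$ is at least $\exp(-n^{a_*-s+o(1)})$. The polygons with $A\ge n^{a_*+\zeta}$ contribute a vanishing fraction of this because of the tilt. Those with $A\le n^{a_*-\zeta}$ do so by \eqref{e_smallA}.

For the second line put $a_*=3-s$. Using \eqref{e_largeA} just below $a_*$, the mean of $\exp(\lambda n^{-s}A)$ is at least $\exp(n^{a_*-s-o(1)})$. So the polygons with $A\le n^{a_*-\zeta}$ contribute a vanishing fraction. Cover the range $n^{a_*+\zeta}\le A\le n^2$ by finitely many intervals $[n^a,n^{a+\zeta/2}]$ with $a_*+\zeta\le a<2$. Since $2a-3\ge a-s+\zeta$, each contributes $o(1)$ by \eqref{e_largeA}.

As $m=n/2-W$, the last two lines follow in the same way from \eqref{e_largeW} and \eqref{e_smallW}. The exponents solve $b-s=4b-3$ and $b-s=3-4b$ respectively.
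\end{proof}

\subsection{The phase boundary and the dense phase}

\begin{proof}[Proof of theorem~\ref{t_phi}]
Write $q=e^{-\lambda}$. Proposition~\ref{p_main} with $h=\lceil\lambda^{-1/(2-\epsilon)}\rceil$ gives $\log(x_c(q)/x_c)\ge h^{-4/3-\epsilon}$. As $\epsilon$ is arbitrary, $x_c(q)-x_c\ge\lambda^{2/3+o(1)}$.

For the converse, choose a $\delta$-good $t$ between $\lambda^{-2/3+2\zeta}$ and $\lambda^{-2/3+\zeta}$, with $\delta$ small compared with $\zeta$. The regular polygons of perimeter $t$ have $\lambda(A+1)\le1$. Joining $k$ of them contributes at least $\big(ct^{-3}(x/x_c)^t\big)^k$ to $G(x,q)$ for $x\ge x_c$. The sum over $k$ diverges once $\log(x/x_c)\ge Ct^{-1}\log t$. Hence $x_c(q)-x_c\le\lambda^{2/3-o(1)}$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t_dense}]
Put $x=x_ce^u$ and $F_L(u)=L^{-2}\log Z_L(x)$, and let $\lambda=u^{3/2-\zeta}$. For small $u$, theorem~\ref{t_phi} shows that $G(x,e^{-\lambda})$ is finite. Since $Z_L(x)\le e^{C\lambda L^2}G(x,e^{-\lambda})$, we get $\limsup_LF_L(u)\le Cu^{3/2-\zeta}$.

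For the lower bound choose a $\zeta$-good $t\in[u^{-1-\zeta},u^{-1-3\zeta}]$. Apply lemma~\ref{l_tiles} to the boundary of the comb above, with $k=\lfloor cLt^{-3/4-\zeta}\rfloor$. It has $N\ge k^2$ vertices, and the resulting polygons have diameter at most $L$. Thus $Z_L(x)\ge(t^{-C}e^{ut/2})^N\ge e^N$, and $\liminf_LF_L(u)\ge u^{3/2+C\zeta}$.

The density is $F_L'(u)$. The function $F_L$ is convex and increasing, and $F_L(0)\to0$ by (C). The last claim therefore follows from
\[
 \frac{F_L(u)-F_L(0)}{u}\le F_L'(u)\le\frac{F_L(2u)-F_L(0)}{u}.\qedhere
\]
\end{proof}

\section{Summary and outlook}

Starting from the estimates (A)--(E), we have found the exponents that describe how honeycomb polygons leave the self-avoiding point, whether towards the convex, the deflated or the dense phase. All of them agree with the predictions of scaling theory.

The main tool was the swap of two adjacent bridges. It changes the area by a determinant, and lemma~\ref{l_swap} turns this into an exponential penalty for thin polygons, with no need to describe how their arcs approach one another. The spiral argument of section~\ref{s_hairpin} ensures that there are enough places to swap.

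Two problems remain. Our bounds hold up to $o(1)$ in the exponent, so they do not give the amplitudes or the Airy scaling function itself. They are also confined to the honeycomb lattice. The operations of section~\ref{s_tech} have natural square lattice counterparts, and the obstacle there is the absence of the exact exponents in (B)--(E).

\begin{thebibliography}{99}

\bibitem{EGRW} I. G. Enting, A. J. Guttmann, L. B. Richmond and N. C. Wormald, Enumeration of almost-convex polygons on the square lattice, \emph{Random Struct. Alg.} \textbf{3} (1992) 445.

\bibitem{Lin} K. Y. Lin, Number of almost-convex polygons on the square lattice, \emph{J. Phys. A} \textbf{25} (1992) 1835.

\bibitem{JJG} W. R. G. James, I. Jensen and A. J. Guttmann, Exact generating function for 2-convex polygons, \emph{J. Phys. A} \textbf{41} (2008) 055001.

\bibitem{LSF} S. Leibler, R. R. P. Singh and M. E. Fisher, Thermodynamic behavior of two-dimensional vesicles, \emph{Phys. Rev. Lett.} \textbf{59} (1987) 1989.

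\bibitem{FGW} M. E. Fisher, A. J. Guttmann and S. G. Whittington, Two-dimensional lattice vesicles and polygons, \emph{J. Phys. A} \textbf{24} (1991) 3095.

\bibitem{PO} T. Prellberg and A. L. Owczarek, On the asymptotics of the finite-perimeter partition function of two-dimensional lattice vesicles, \emph{Commun. Math. Phys.} \textbf{201} (1999) 493.

\bibitem{Nienhuis} B. Nienhuis, Exact critical point and critical exponents of $O(n)$ models in two dimensions, \emph{Phys. Rev. Lett.} \textbf{49} (1982) 1062.

\bibitem{Duplantier} B. Duplantier, Exact fractal area of two-dimensional vesicles, \emph{Phys. Rev. Lett.} \textbf{64} (1990) 493.

\bibitem{MLFC} A. C. Maggs, S. Leibler, M. E. Fisher and C. J. Camacho, Size of an inflated vesicle in two dimensions, \emph{Phys. Rev. A} \textbf{42} (1990) 691.

\bibitem{RGJ} C. Richard, A. J. Guttmann and I. Jensen, Scaling function and universal amplitude combinations for self-avoiding polygons, \emph{J. Phys. A} \textbf{34} (2001) L495.

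\bibitem{Cardy} J. Cardy, Exact scaling functions for self-avoiding loops and branched polymers, \emph{J. Phys. A} \textbf{34} (2001) L665.

\bibitem{Prellberg} T. Prellberg, Uniform $q$-series asymptotics for staircase polygons, \emph{J. Phys. A} \textbf{28} (1995) 1289.

\bibitem{DCS} H. Duminil-Copin and S. Smirnov, The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$, \emph{Ann. Math.} \textbf{175} (2012) 1653.

\bibitem{O4} OpenAI, Mass and covering exponents for fixed-length honeycomb walks, preprint (26 September 2026), \texttt{github.com/openai/math}.

\bibitem{O1} OpenAI, Radial transfer estimates and polygon length laws for honeycomb walks, preprint (26 September 2026), \texttt{github.com/openai/math}.

\bibitem{O10} OpenAI, Renewal and changes of law for critical honeycomb walks, preprint (26 September 2026), \texttt{github.com/openai/math}.

\bibitem{Kesten} H. Kesten, On the number of self-avoiding walks, \emph{J. Math. Phys.} \textbf{4} (1963) 960.

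\bibitem{Janson} S. Janson, Brownian excursion area, Wright's constants in graph enumeration, and other Brownian areas, \emph{Probab. Surveys} \textbf{4} (2007) 80.

\bibitem{Madras} N. Madras, Critical behaviour of self-avoiding walks that cross a square, \emph{J. Phys. A} \textbf{28} (1995) 1535.

\bibitem{DKY} H. Duminil-Copin, G. Kozma and A. Yadin, Supercritical self-avoiding walks are space-filling, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{50} (2014) 315.

\bibitem{HW} J. M. Hammersley and D. J. A. Welsh, Further results on the rate of convergence to the connective constant of the hypercubical lattice, \emph{Quart. J. Math.} \textbf{13} (1962) 108.

\bibitem{NP} J. Neveu and J. Pitman, Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion, \emph{S\'eminaire de Probabilit\'es XXIII}, Lecture Notes in Math. \textbf{1372} (1989) 239.

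\bibitem{PPZ} R. Paturi, P. Pudl\'ak and F. Zane, Satisfiability coding lemma, \emph{Chicago J. Theoret. Comput. Sci.} (1999), article 11.

\end{thebibliography}

\end{document}
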